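\documentclass[a4paper, 12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\def\bbz{\mathbb{Z}}
\def\bbr{\mathbb{R}}
\def\bbq{\mathbb{Q}}
\def\bbc{\mathbb{C}}
\def\Gal{\operatorname{Gal}}
\def\Hom{\operatorname{Hom}}
\def\Fbar{\overline{F}}
\def\Ftr{F^{\mathrm{tr}}}
\def\Ftrs{F^{\mathrm{trs}}}
\def\ab{\mathrm{ab}}

\begin{document}

\title{Orders and zero divisors for absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

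\begin{abstract}
We determine which absolute Galois groups, regarded as abstract groups, admit a left-invariant total order: they are the torsion-free prosolvable ones. More precisely, every field has a largest Galois extension with left-orderable Galois group, namely its maximal totally real solvable extension.

The main step is to show that every left-orderable profinite group is prosolvable. In particular, non-abelian free profinite groups are not left-orderable. We also prove that Kaplansky's zero divisor conjecture and the strong Atiyah conjecture hold for all torsion-free absolute Galois groups, orderable or not.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent This paper is about the properties that an absolute Galois group retains when its topology is forgotten. The oldest result of this kind describes its torsion.

\begin{Theorem}[Artin--Schreier, {\cite{AS}}]\label{thm:AS}
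Every non-trivial element of finite order in the absolute Galois group of a field $F$ is an involution. The fixed fields of the involutions are the real closures of $F$. In particular, the group is torsion-free if and only if $F$ is not formally real.
\end{Theorem}

Once a group is known to be torsion-free, two further questions are customary: can it be ordered, and do its group algebras have zero divisors? We answer both for the absolute Galois group of an arbitrary field.

Recall that a group is \emph{left-orderable} if it has a total order invariant under left multiplication. It is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\bbz$. The two notions are related as follows.

\begin{Theorem}[Burns--Hale, {\cite{BH}}; Witte Morris, {\cite{WM}}]\label{thm:BH}
Locally indicable groups are left-orderable. Amenable left-orderable groups are locally indicable.
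\end{Theorem}

Without amenability the second statement is false, as Bergman showed in \cite{Bergman}. A profinite group is amenable as a topological group, but this is of no help. An order need not be measurable, and the underlying abstract group usually contains non-abelian free groups.

For profinite groups there are familiar examples on both sides. Free pro-$p$ groups are locally indicable. The principal congruence subgroups of $\mathrm{SL}_3(\bbz_p)$ are not left-orderable, by Witte's theorem \cite{Witte} on subgroups of finite index in $\mathrm{SL}_3(\bbz)$. These examples say little about a free profinite group, whose Sylow subgroups are all free pro-$p$. We have not found the orderability question for Galois groups stated in print, and we know of no published result that decides it even for the absolute Galois group of $\bbc(t)$.

\begin{Definition}
Let $F$ be a field with separable closure $\Fbar$. Let $\Ftr\subseteq\Fbar$ be the subfield fixed by all elements of finite order in $\Gal(\Fbar/F)$. Let $\Ftrs$ be the largest Galois extension of $F$ inside $\Ftr$ with prosolvable Galois group. We call $\Ftrs$ the \emph{maximal totally real solvable extension} of $F$.
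\end{Definition}

If $F$ is not formally real, then $\Ftrs$ is just the maximal solvable extension of $F$.

\begin{Theorem}[{Theorem~\ref{thm:largest}, Corollary~\ref{cor:absolute}}]\label{thm:main}
For every field $F$, the extension $\Ftrs/F$ is the largest Galois extension of $F$ with left-orderable Galois group. Moreover, the following are equivalent.
\begin{enumerate}
\item[{\rm (i)}] The group $\Gal(\Fbar/F)$ is left-orderable.
\item[{\rm (ii)}] The group $\Gal(\Fbar/F)$ is locally indicable.
\item[{\rm (iii)}] The field $F$ is not formally real, and all its finite Galois extensions are solvable.
\end{enumerate}
\end{Theorem}

Thus the absolute Galois group of $\bbq_p$ is left-orderable, while those of $\bbq(i)$, $\bbq^{\ab}$ and $\bbc(t)$ are torsion-free but not left-orderable. One can also read the theorem as a criterion for solvability. An algebraic number can be expressed by radicals if and only if it lies in a Galois extension of $\bbq(i)$ whose Galois group can be ordered.

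The implication from (iii) to (ii) follows quickly from a theorem of Whaples \cite{Whaples} on $\bbz_p$-extensions. The substance of Theorem~\ref{thm:main} lies in the other direction, and this part is not specific to fields.

\subsubsection*{\textbf{\textup{Profinite groups.}}} The obstruction to ordering a profinite group is carried by its finite perfect quotients.

\begin{Theorem}[{Theorem~\ref{thm:lifting}, Corollary~\ref{cor:prosolvable}}]\label{thm:intropro}
Let $Q$ be a finite perfect group. There is a finitely generated group $\Gamma_Q$ with a surjection $\Gamma_Q\to Q$ such that:
\begin{enumerate}
\item[{\rm (i)}] every homomorphism from $\Gamma_Q$ to a left-orderable group is trivial;
\item[{\rm (ii)}] the map $\Gamma_Q\to Q$ lifts along every continuous surjection $H\to Q$ with $H$ profinite.
\end{enumerate}
Consequently, every left-orderable profinite group is prosolvable.
\end{Theorem}

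For the alternating group $A_5$ one can take
\[
\Gamma_{A_5}=(C_3\ast C_5)\times_{A_5}(C_2\ast C_5)\times_{A_5}(C_2\ast C_3),
\]
where $C_n$ is cyclic of order $n$. Each factor is generated by torsion, and so cannot act on the line. Each factor also avoids one prime, which lets it lift through extensions of $A_5$ by pro-$p$ groups for that prime.

\begin{Remark}
Two known constructions stand behind this one. The first is the splitting of a Frattini cover into a fibre product with one factor for each prime, which is standard in field arithmetic, see \cite[Chapter~22]{FJ}. The second is the Hantzsche--Wendt group studied by Promislow \cite{Promislow}, a torsion-free group that is not left-orderable and lies in a product of three infinite dihedral groups. Our factors are in general not amenable, so Theorem~\ref{thm:BH} does not apply, and we have to examine the dynamics on the line directly.
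\end{Remark}

\subsubsection*{\textbf{\textup{Group algebras.}}} An order is the usual means of proving that a group algebra is a domain. By Theorem~\ref{thm:main} it is not available for most fields of arithmetic interest. Hilbert's Theorem 90 provides a substitute.

\begin{Theorem}[{Proposition~\ref{prop:torsionfree}, Theorem~\ref{thm:domain}}]\label{thm:introdomain}
Let $F$ be a field that is not formally real, and let $G=\Gal(\Fbar/F)$.
\begin{enumerate}
\item[{\rm (i)}] The group $G$ is an inverse limit of torsion-free virtually metabelian profinite groups.
\item[{\rm (ii)}] For every field $k$, the abstract group algebra $k[G]$ embeds in a division ring.
\item[{\rm (iii)}] The abstract group $G$ satisfies the strong Atiyah conjecture over $\bbc$.
\end{enumerate}
\end{Theorem}

For fields of characteristic $0$ containing all roots of unity, Kucharczyk and Scholze \cite[\S 4.3, \S 5.1]{KS} use Theorem 90 to make $G$ act freely on a compact connected space of characters of $\Fbar^\times$. A form of (i) for such fields is implicit in their work. Our proof of (i) uses the same element furnished by Theorem 90, together with an argument in the style of Artin and Schreier at the prime $2$. Deducing (ii) and (iii) from a supply of torsion-free elementary amenable quotients is a standard method, cf.~\cite{LS}.

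We do not settle the intermediate property of unique products, nor the analogue of Theorem~\ref{thm:main} for arbitrary profinite groups.

\begin{Question}
Does every torsion-free absolute Galois group have the unique product property? Is every left-orderable profinite group locally indicable?
\end{Question}

The paper is arranged as follows. Section~\ref{sec:prelim} collects classical facts about actions on the line. Section~\ref{sec:fibre} treats fibre products, and Section~\ref{sec:profinite} applies this to prove Theorem~\ref{thm:intropro}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:galois}, and Theorem~\ref{thm:introdomain} in Section~\ref{sec:algebras}.

\subsubsection*{\textbf{\textup{Notation.}}} We write $G_F=\Gal(\Fbar/F)$, and $F^{\ab}$ for the maximal abelian extension of $F$ in $\Fbar$. Homomorphisms are not assumed continuous unless we say so. All actions on $\bbr$ are by increasing homeomorphisms.

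\section{Preliminaries on orderable groups}\label{sec:prelim}

\noindent The material in this section is classical; see \cite{DNR} for a systematic account. We use the following three facts without proof.
\begin{itemize}
\item A countable left-orderable group acts faithfully on $\bbr$.
\item A group of order-preserving bijections of a totally ordered set is left-orderable.
\item (H\"older's theorem.) A group with an archimedean bi-invariant total order has an order-preserving embedding into $(\bbr,+)$. The embedding is unique up to a positive scalar.
\end{itemize}

\begin{Definition}
A group is \emph{totally non-left-orderable} if every homomorphism from it to a left-orderable group is trivial.
\end{Definition}

For a countable group this says that every action on $\bbr$ is trivial. A group generated by elements of finite order is totally non-left-orderable, because left-orderable groups are torsion-free.

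\subsection{Minimal sets}
Suppose that a group acts on $\bbr$ without a global fixed point. Then every non-empty invariant set is unbounded in both directions, since a finite supremum or infimum would be fixed.

\begin{Lemma}\label{lem:minimal}
Let a finitely generated group $\Delta$ act on $\bbr$ without a global fixed point. Then at least one of the following holds.
\begin{enumerate}
\item[{\rm (i)}] There is a closed discrete non-empty $\Delta$-invariant set.
\item[{\rm (ii)}] There is a \emph{least} closed non-empty $\Delta$-invariant set, that is, one contained in all the others.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $I$ be a compact interval containing $0$ and its images under a finite symmetric generating set. The union of the translates of $I$ is connected and invariant, so it equals $\bbr$. Hence every orbit meets $I$. By compactness and Zorn's lemma there is a minimal closed non-empty invariant set $\Lambda$.

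The set of accumulation points of $\Lambda$ is closed and invariant. If it is empty, we are in case (i). Otherwise it is all of $\Lambda$, and we claim that $\Lambda$ lies in the closure of every orbit $\Delta x$.

For $x\in\Lambda$ this is minimality. If $x\notin\Lambda$, then $x$ lies in a bounded component $(a,b)$ of $\bbr\smallsetminus\Lambda$. Let $y\in\Lambda$. The orbit of $a$ is dense in $\Lambda$ and $y$ is not isolated, so there are distinct points $\delta_na$ converging to $y$. The intervals $\delta_n(a,b)$ are pairwise disjoint, so their lengths tend to $0$. Thus $\delta_nx\to y$.
\end{proof}

In case (i) the invariant set is order-isomorphic to $\bbz$, and $\Delta$ acts on it through a non-zero homomorphism $\Delta\to\bbz$. An element of $\Delta$ that fixes some $x\in\bbr$ also fixes the largest point of this set that is $\le x$. It therefore fixes the set pointwise.

\subsection{Translation homomorphisms}

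\begin{Lemma}\label{lem:holder}
Let $\Gamma$ act on $\bbr$, and let $M\subseteq\Gamma$ be a normal subgroup without a global fixed point. Suppose that there is a non-empty $M$-invariant set $Z\subseteq\bbr$ such that every element of $M$ having a fixed point in $\bbr$ fixes $Z$ pointwise. Then there are a non-zero homomorphism $\tau\colon M\to\bbr$ and a homomorphism $c\colon\Gamma\to\bbr_{>0}$ with
\[
\tau(\gamma m\gamma^{-1})=c(\gamma)\,\tau(m)\qquad\text{for all }\gamma\in\Gamma,\ m\in M.
\]
\end{Lemma}

\begin{proof}
Let $M_0$ be the set of elements of $M$ that have a fixed point. It is the pointwise stabiliser of $Z$ in $M$, and hence a proper normal subgroup of $M$. Let $P$ be the set of $m\in M$ with $m(x)>x$ for all $x\in\bbr$. Then $M$ is the disjoint union of $P$, $M_0$ and $P^{-1}$.

The set $P$ is closed under products and under conjugation. Evaluating at a point of $Z$ shows that $PM_0=P$. So $P$ is the positive cone of a bi-invariant order on $M/M_0$. This order is archimedean, as $m^n(z)\to\infty$ for $m\in P$ and $z\in Z$.

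Let $\tau$ be the embedding of $M/M_0$ given by H\"older's theorem. Conjugation by $\gamma\in\Gamma$ preserves $P$ and $M_0$. By the uniqueness in that theorem, it multiplies $\tau$ by a positive scalar $c(\gamma)$.
\end{proof}

\section{Fibre products over finite groups}\label{sec:fibre}

\noindent Throughout this section $Q$ is a finite group. We fix finitely generated groups $\Gamma_1,\dots,\Gamma_r$, each with a surjection onto $Q$, and put
\[
\Gamma=\Gamma_1\times_Q\dots\times_Q\Gamma_r .
\]
Let $N_j$ be the kernel of $\Gamma_j\to Q$, viewed as a normal subgroup of $\Gamma$. The groups $N_j$ are finitely generated and commute with one another. Their product has index $|Q|$ in $\Gamma$, so $\Gamma$ is finitely generated. The projection $\Gamma\to\Gamma_j$ is surjective with kernel $\prod_{k\neq j}N_k$.

\begin{Proposition}\label{prop:fibre}
If every $\Gamma_j$ is totally non-left-orderable, then so is $\Gamma$.
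\end{Proposition}

We keep the hypothesis of the proposition for the rest of the section, and begin with the abelian obstructions.

\begin{Lemma}\label{lem:transfer}
Every $\Gamma$-invariant homomorphism $N_j\to\bbr$ is zero. Moreover, $\Hom(\Gamma,\bbr)=0$.
\end{Lemma}

\begin{proof}
A $\Gamma$-invariant homomorphism $\tau\colon N_j\to\bbr$ is $\Gamma_j$-invariant. Its composite with the transfer $\Gamma_j\to N_j/[N_j,N_j]$ is a homomorphism $\Gamma_j\to\bbr$ whose restriction to $N_j$ is $|Q|\,\tau$. This homomorphism vanishes because $\bbr$ is left-orderable, so $\tau=0$.

A homomorphism $\Gamma\to\bbr$ restricts to an invariant homomorphism on each $N_j$. It therefore vanishes on a subgroup of finite index, and hence everywhere.
\end{proof}

Given an action of $\Gamma$ on $\bbr$, call the index $j$ \emph{active} if $N_j$ has no global fixed point.

\begin{Lemma}\label{lem:active}
For any action of $\Gamma$ on $\bbr$, at most one index is active.
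\end{Lemma}

\begin{proof}
First note that if $j$ is active, then there is no set $Z$ as in Lemma~\ref{lem:holder} for $M=N_j$. Indeed, the character $c$ would be trivial since $\Hom(\Gamma,\bbr)=0$. Then $\tau$ would be a non-zero invariant homomorphism, contrary to Lemma~\ref{lem:transfer}.

Now let $j\neq k$ both be active. A closed discrete non-empty $N_j$-invariant set would be such a set $Z$, by the observation after Lemma~\ref{lem:minimal}. So there is none, and $N_j$ has a least closed non-empty invariant set $\Lambda_j$. As $N_j$ is normal, $\Lambda_j$ is invariant under $\Gamma$.

Let $m\in N_k$ have a fixed point. Since $m$ commutes with $N_j$, its fixed set is closed, non-empty and $N_j$-invariant, and therefore contains $\Lambda_j$. Thus $Z=\Lambda_j$ satisfies the hypothesis of Lemma~\ref{lem:holder} for $M=N_k$. This contradicts the first paragraph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibre}]
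Suppose that $\Gamma$ acts non-trivially on $\bbr$. Each component of the complement of the global fixed set is an invariant open interval. Restricting to one of them, we may assume that there is no global fixed point.

Since $\Hom(\Gamma,\bbz)=0$, case (i) of Lemma~\ref{lem:minimal} does not occur. So $\Gamma$ has a least closed non-empty invariant set $\Lambda$. If $k$ is not active, then the fixed set of $N_k$ is closed, non-empty and $\Gamma$-invariant. Hence $N_k$ fixes $\Lambda$ pointwise.

By Lemma~\ref{lem:active} there is an index $j$ such that no $k\neq j$ is active. The action of $\Gamma$ on the ordered set $\Lambda$ then factors through $\Gamma/\prod_{k\neq j}N_k=\Gamma_j$. Its image is left-orderable, and so is trivial. Thus every point of $\Lambda$ is a global fixed point, a contradiction.
\end{proof}

\section{Left-orderable profinite groups}\label{sec:profinite}

\subsection{The groups $\Gamma_Q$}
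Let $Q\neq1$ be a finite perfect group, and let $p$ be a prime dividing $|Q|$. The elements of order prime to $p$ generate a normal subgroup of $Q$. The quotient is a perfect $p$-group, and hence trivial. We may therefore choose a generating set $X_p$ of $Q$ consisting of elements of order prime to $p$.

Let $\Gamma_p$ be the free product of the cyclic groups $\langle x\rangle$ for $x\in X_p$, with its natural surjection onto $Q$. We define $\Gamma_Q$ to be the fibre product over $Q$ of the groups $\Gamma_p$, for $p$ dividing $|Q|$. For $Q=1$ we put $\Gamma_Q=1$.

\begin{Theorem}\label{thm:lifting}
The group $\Gamma_Q$ is finitely generated and totally non-left-orderable. For every continuous surjection $\pi\colon H\to Q$ from a profinite group, there is a homomorphism $\Gamma_Q\to H$ whose composite with $\pi$ is the natural surjection $\Gamma_Q\to Q$.
\end{Theorem}

\begin{proof}
We may assume $Q\neq1$. Each $\Gamma_p$ is generated by finitely many elements of finite order, so the first assertion follows from Proposition~\ref{prop:fibre}.

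For the second, use compactness and Zorn's lemma to replace $H$ by a minimal closed subgroup mapping onto $Q$. Let $K=\ker\pi$. We use Sylow theory and the Schur--Zassenhaus theorem for profinite groups, \cite[\S 2.3]{RZ}.

If $K_p$ is a Sylow $p$-subgroup of $K$, the Frattini argument gives $H=K\cdot N_H(K_p)$. By minimality, $K_p$ is normal in $H$. It follows that $K=\prod_pK_p$. If $p$ does not divide $|Q|$, then $K_p$ is a normal Sylow subgroup of $H$. It then has a closed complement, which maps onto $Q$, and minimality forces $K_p=1$.

For $p$ dividing $|Q|$ put $H_p=H/\prod_{\ell\neq p}K_\ell$. This is an extension of $Q$ by the pro-$p$ group $K_p$. The natural map from $H$ to the fibre product of the $H_p$ over $Q$ is an isomorphism, as it induces isomorphisms on $Q$ and on $\prod_pK_p$.

It remains to lift $\Gamma_p\to Q$ to $H_p$. Let $x\in X_p$. The preimage of $\langle x\rangle$ in $H_p$ is an extension of a group of order prime to $p$ by a pro-$p$ group, so it splits. Thus each free factor of $\Gamma_p$ lifts to $H_p$, and so does $\Gamma_p$. The fibre product of these lifts is the required homomorphism.
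\end{proof}

\subsection{Homomorphisms to orderable groups}
The \emph{prosolvable residual} of a profinite group $H$ is the smallest closed normal subgroup $R$ with $H/R$ prosolvable. The quotient of $H$ by the closure of $[R,R]$ is again prosolvable. Hence every continuous finite quotient of $R$ is perfect.

\begin{Corollary}\label{cor:prosolvable}
Let $H$ be a profinite group with prosolvable residual $R$, and let $\rho$ be a homomorphism from $H$ to a left-orderable group. Then $R\cap\ker\rho$ is dense in $R$. In particular, if $H$ is left-orderable, then it is prosolvable.
\end{Corollary}

\begin{proof}
Let $R\to Q$ be a continuous finite quotient. As $Q$ is perfect, Theorem~\ref{thm:lifting} gives a homomorphism $\Gamma_Q\to R$ whose image maps onto $Q$. This image lies in $\ker\rho$. So $R\cap\ker\rho$ maps onto every continuous finite quotient of $R$.
\end{proof}

\begin{Example}
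If a group has a non-solvable finite quotient, then its profinite completion is not left-orderable. This applies to free groups of rank at least two and to fundamental groups of closed surfaces of genus at least two.
\end{Example}

\section{Galois groups as left-orderable groups}\label{sec:galois}

\subsection{Existence of $\bbz_p$-extensions}
The next lemma is essentially due to Whaples \cite{Whaples}. We include a proof, since we need a precise hypothesis at the prime $2$.

\begin{Lemma}\label{lem:whaples}
Let $L$ be a field with a cyclic extension of prime degree $p$. If $p=2$ and $\operatorname{char}L\neq2$, assume in addition that some sum of two squares in $L$ is not a square. Then $L$ has a Galois extension with group $\bbz_p$.
\end{Lemma}

\begin{proof}
It suffices to find a non-zero continuous homomorphism $G_L\to\bbz_p$. Let $\chi\colon G_L\to\bbz/p$ be a non-zero continuous character. If $\operatorname{char}L=p$, then $\mathrm{H}^2(G_L,\bbz/p)=0$ by \cite[Chapter~II, \S 2.2]{Serre}, so $\chi$ lifts step by step to $\bbz_p$.

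Assume $\operatorname{char}L\neq p$. Let $L_\infty=L(\mu_{p^\infty})$ and $\Delta=\Gal(L_\infty/L)\subseteq\bbz_p^\times$. If $\Delta$ is infinite, it maps onto $\bbz_p$ and we are done.

Suppose that $\Delta$ is finite of order prime to $p$. By Kummer theory, the restriction of $\chi$ to $G_{L_\infty}$ lifts to a continuous homomorphism $G_{L_\infty}\to\bbz_p$. The corestriction of this lift to $G_L$ reduces modulo $p$ to $|\Delta|\,\chi\neq0$.

The remaining case is $p=2$ and $\Delta=\{\pm1\}$, so that $L_\infty=L(i)\neq L$. Let $\varepsilon\colon G_L\to\{\pm1\}$ be the corresponding character. Let $G_L$ act on $\overline L^\times$ by $\sigma\ast x=\sigma(x)^{\varepsilon(\sigma)}$. This action is trivial on $\mu_{2^\infty}$, and its invariants are the elements of $L(i)$ of norm $1$.

By hypothesis there is $z\in L(i)^\times$ whose norm $z\bar z$ is not a square in $L$. Put $u_0=z/\bar z$ and choose elements $u_n$ with $u_n^2=u_{n-1}$. The maps $\sigma\mapsto(\sigma\ast u_n)/u_n$ are compatible continuous homomorphisms $G_L\to\mu_{2^n}$. Together they define a continuous homomorphism $G_L\to\bbz_2$.

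If this were zero, then $u_1$ would be an element of $L(i)$ of norm $1$. By Theorem 90 we could write $u_1=y/\bar y$. Then $z/y^2\in L$, and $z\bar z$ would be a square in $L$, a contradiction.
\end{proof}

\subsection{The largest orderable extension}

\begin{Theorem}\label{thm:largest}
Let $F$ be a field. The group $\Gal(\Ftrs/F)$ is locally indicable. Every Galois extension of $F$ in $\Fbar$ with left-orderable Galois group is contained in $\Ftrs$.
\end{Theorem}

\begin{proof}
Let $M/F$ have left-orderable Galois group. This group is torsion-free, so the elements of finite order in $G_F$ act trivially on $M$. It is prosolvable by Corollary~\ref{cor:prosolvable}. Hence $M\subseteq\Ftrs$.

Now let $\Gamma\neq1$ be a finitely generated subgroup of $\Gal(\Ftrs/F)$, with fixed field $L$. Its closure $\Gal(\Ftrs/L)$ is prosolvable and non-trivial. So $L$ has a cyclic extension $L'\subseteq\Ftrs$ of some prime degree $p$.

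We check the additional hypothesis of Lemma~\ref{lem:whaples}. Let $p=2\neq\operatorname{char}L$ and write $L'=L(\sqrt a)$. By Theorem~\ref{thm:AS}, every real closure of $L$ in $\Fbar$ is the fixed field of an involution in $G_F$, and so contains $L'$. Thus $a$ is positive for every ordering of $L$. By Artin's theorem on totally positive elements, $a$ is a sum of squares in $L$; this includes the case where $L$ has no ordering. Since $a$ is not a square, some sum of two squares is not a square.

So there is a $\bbz_p$-extension $L_\infty/L$, and we claim that it lies in $\Ftrs$. The elements of finite order in $G_F$ belong to $G_L$ and map trivially to $\bbz_p$. Hence $L_\infty\subseteq\Ftr$, and so
\[
L_\infty\subseteq(\Ftrs)^{\ab}\cap\Ftr .
\]
The field on the right is Galois over $F$ with prosolvable group, so it equals $\Ftrs$.

The image of $\Gamma$ in $\Gal(L_\infty/L)\cong\bbz_p$ is dense. It is therefore a non-zero finitely generated torsion-free abelian group, and maps onto $\bbz$.
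\end{proof}

\begin{Corollary}\label{cor:absolute}
Conditions {\rm (i)}, {\rm (ii)} and {\rm (iii)} of Theorem~\ref{thm:main} are equivalent.
\end{Corollary}

\begin{proof}
By Theorem~\ref{thm:AS}, condition (iii) says that $\Ftrs=\Fbar$. So Theorem~\ref{thm:largest} shows that (i) implies (iii) and that (iii) implies (ii). Finally, (ii) implies (i) by Theorem~\ref{thm:BH}.
\end{proof}

\section{Group algebras}\label{sec:algebras}

\subsection{Torsion-free quotients}

\begin{Proposition}\label{prop:torsionfree}
Let $F$ be a field that is not formally real, and let $E/F$ be a finite Galois extension. Put $K=E^{\ab}$ and $M=K^{\ab}$. Then $M/F$ is Galois, and $\Gal(M/F)$ is torsion-free and virtually metabelian.
\end{Proposition}

\begin{proof}
Both $K$ and $M$ are stable under $G_F$, and $\Gal(M/E)$ is a metabelian subgroup of finite index. So only the absence of torsion needs proof.

The field $K$ contains all roots of unity in $\Fbar$. By Kummer theory, and by the vanishing of $\mathrm{H}^2(G_K,\bbz/p)$ for $p=\operatorname{char}K$, the group of continuous characters of $G_K$ is divisible. Its Pontryagin dual $\Gal(M/K)$ is therefore torsion-free.

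Suppose that $\sigma\in\Gal(M/F)$ has prime order $p$. Then $\sigma$ acts non-trivially on $K$, so $K$ is cyclic of degree $p$ over its fixed field $L=K^\sigma$.

If $\operatorname{char}F=p$, then $K/L$ embeds in a cyclic extension of degree $p^2$. This extension lies in $M$, and $\sigma$ generates its Galois group. That is impossible, so $\operatorname{char}F\neq p$.

Let $\zeta$ be a primitive $p$-th root of unity. It is fixed by $\sigma$, because $\operatorname{Aut}(\mu_p)$ has order $p-1$. As in \cite[\S 4.3]{KS}, Theorem 90 gives $\alpha\in K^\times$ with $\sigma\alpha=\zeta\alpha$. Choose $\beta\in M$ with $\beta^p=\alpha$. Then $\sigma\beta=\xi\beta$ with $\xi^p=\zeta$, and $\sigma\xi=\zeta^k\xi$ for some integer $k$. Hence
\[
1=\frac{\sigma^p\beta}{\beta}=\prod_{j=0}^{p-1}\sigma^j\xi=\zeta^{\,1+kp(p-1)/2}.
\]
This forces $p=2$ and $k$ odd. So $\xi=i$ is a square root of $-1$ with $\sigma i=-i$. In particular, $-1$ is not a square in $M^\sigma$.

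We now construct an ordering of $F$. Let $P$ be the set of elements of $F^\times$ that are squares in $L$. It is closed under multiplication. For $a\in F^\times$ we have $\sqrt a\in K$ and $\sigma\sqrt a=\pm\sqrt a$, so exactly one of $a$ and $-a$ lies in $P$.

Let $a=x^2$ and $b=y^2$ lie in $P$, with $x,y\in L$. The element $x+iy\in K^\times$ has a square root $w\in M$, and
\[
a+b=(x+iy)\,\sigma(x+iy)=(w\,\sigma w)^2 .
\]
Thus $a+b$ is a non-zero square in $M^\sigma$. Then $-(a+b)$ is not a square in $M^\sigma$, so $a+b\in P$. Hence $P$ is the set of positive elements of an ordering of $F$, contrary to our assumption.
\end{proof}

As $E$ varies, the fields $M$ form a directed system with union $\Fbar$. This proves Theorem~\ref{thm:introdomain}(i).

\subsection{Zero divisors and von Neumann dimensions}
A torsion-free group $\Gamma$ satisfies the \emph{strong Atiyah conjecture over $\bbc$} if, for every $A\in\mathrm{M}_n(\bbc[\Gamma])$, the kernel of $A$ on $\ell^2(\Gamma)^n$ has integral von Neumann dimension. We need the following published results.
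\begin{enumerate}
\item[(a)] If $\Gamma$ is torsion-free and elementary amenable and $k$ is a field, then $k[\Gamma]$ is an Ore domain, and so embeds in a division ring (Kropholler--Linnell--Moody, \cite{KLM}).
\item[(b)] Torsion-free elementary amenable groups satisfy the strong Atiyah conjecture over $\bbc$ (Linnell, \cite{Linnell}).
\item[(c)] Let $\Gamma$ be finitely generated, and let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be normal subgroups with trivial intersection and sofic quotients. Then for $A\in\mathrm{M}_n(\bbc[\Gamma])$, the von Neumann dimensions of the kernels of the images of $A$ over $\Gamma/\Gamma_j$ converge to that of the kernel of $A$ (Jaikin-Zapirain, \cite{JZ}).
\end{enumerate}
Virtually metabelian groups are elementary amenable, and in particular sofic.

\begin{Theorem}\label{thm:domain}
Let $F$ be a field that is not formally real. Then $k[G_F]$ embeds in a division ring for every field $k$, and $G_F$ satisfies the strong Atiyah conjecture over $\bbc$.
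\end{Theorem}

\begin{proof}
For a finite Galois extension $E/F$, let $Q_E$ be the quotient of $G_F$ given by Proposition~\ref{prop:torsionfree}. By (a), $k[Q_E]$ embeds in a division ring $D_E$. Choose an ultrafilter on the directed set of all $E$ that contains every set $\{E\mid E\supseteq E_0\}$. Let $D$ be the corresponding ultraproduct of the $D_E$; it is a division ring. Any finite subset of $G_F$ injects into $Q_E$ for all sufficiently large $E$. Hence the natural map $k[G_F]\to D$ is injective.

A matrix $A$ over $\bbc[G_F]$ is defined over a finitely generated subgroup $\Gamma$, and the dimension of its kernel may be computed over $\Gamma$. Since $\Gamma$ is countable, there is a sequence $E_1\subseteq E_2\subseteq\cdots$ such that the kernels $\Gamma_j$ of the maps $\Gamma\to Q_{E_j}$ have trivial intersection. The groups $\Gamma/\Gamma_j$ are torsion-free and virtually metabelian. By (b) and (c), the dimension of the kernel of $A$ is a limit of integers, and hence an integer.
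\end{proof}

If $F$ is formally real, then $G_F$ contains an involution $c$, and $(1-c)(1+c)=0$. Thus $k[G_F]$ is a domain precisely when $F$ is not formally real.

\begin{thebibliography}{99}

\bibitem{AS}
E.~Artin and O.~Schreier, \emph{Eine Kennzeichnung der reell abgeschlossenen K\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{5} (1927), 225--231.

\bibitem{Bergman}
G.~M. Bergman, \emph{Right orderable groups that are not locally indicable}, Pacific J. Math. \textbf{147} (1991), 243--248.

\bibitem{BH}
R.~G. Burns and V.~W.~D. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. \textbf{15} (1972), 441--445.

\bibitem{DNR}
B.~Deroin, A.~Navas and C.~Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.

\bibitem{FJ}
M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer-Verlag, Berlin, 2008.

\bibitem{JZ}
A.~Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. \textbf{29} (2019), 464--538.

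\bibitem{KLM}
P.~H. Kropholler, P.~A. Linnell and J.~A. Moody, \emph{Applications of a new $K$-theoretic theorem to soluble group rings}, Proc. Amer. Math. Soc. \textbf{104} (1988), 675--684.

\bibitem{KS}
R.~A. Kucharczyk and P.~Scholze, \emph{Topological realisations of absolute Galois groups}, Cohomology of arithmetic groups, Springer Proc. Math. Stat., vol.~245, Springer, Cham, 2018, pp.~201--288.

\bibitem{Linnell}
P.~A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.

\bibitem{LS}
P.~A. Linnell and T.~Schick, \emph{Finite group extensions and the Atiyah conjecture}, J. Amer. Math. Soc. \textbf{20} (2007), 1003--1051.

\bibitem{Promislow}
S.~D. Promislow, \emph{A simple example of a torsion-free, non unique product group}, Bull. London Math. Soc. \textbf{20} (1988), 302--304.

\bibitem{RZ}
L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, second ed., Springer-Verlag, Berlin, 2010.

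\bibitem{Serre}
J.-P. Serre, \emph{Galois cohomology}, Springer-Verlag, Berlin, 1997.

\bibitem{Whaples}
G.~Whaples, \emph{Algebraic extensions of arbitrary fields}, Duke Math. J. \textbf{24} (1957), 201--204.

\bibitem{Witte}
D.~Witte, \emph{Arithmetic groups of higher $\bbq$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. \textbf{122} (1994), 333--340.

\bibitem{WM}
D.~Witte Morris, \emph{Amenable groups that act on the line}, Algebr. Geom. Topol. \textbf{6} (2006), 2509--2518.

\end{thebibliography}

\end{document}
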